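\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathfrak A}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Simple Kazhdan groups and the Farey tessellation]{Simple Kazhdan groups associated with the \\ Farey tessellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dimension group of the Farey AF algebra has an analogue in $n$
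variables, acted on by the group $\Gamma_n$ that is generated by
$SL_n(\Z)$ and the map $x_1\mapsto x_1+\max(x_2,0)$. For $n=2$ this
is Thompson's group $T$, which has the Haagerup property. We prove
that $\Gamma_n$ is simple for $n\geq 3$ and has Kazhdan's property
(T) for $n\geq 100$. This gives infinite simple Kazhdan groups of
homeomorphisms of spheres.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
The matrix $B=\left[\begin{smallmatrix} 1&1\\0&1\end{smallmatrix}\right]$
fixes the horizontal axis pointwise. It is therefore the product of
two homeomorphisms of the plane, each moving only one half-plane. One
of them is
\[
\mu(x_1,x_2)=(x_1+x_2^+,x_2),\qquad x^+=\max(x,0).
\]
Together with $SL_2(\Z)$ this map generates \emph{Thompson's group}
$T$, in its realization by the piecewise linear maps that carry one
Farey subdivision of the plane onto another (cf. \cite{Us}).

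The same subdivisions define the \emph{Farey AF algebra} $\A$ of
Mundici \cite{Mu1} and Boca \cite{Bo}. Its dimension group consists of
the piecewise linear functions with integer coefficients on a sector
of the plane \cite{Mu1,Mu2}. On all of $\R^n$ such functions form a
dimension group $\DD_n$, and so determine a stable AF algebra
$\A^{(n)}$. The algebra $\A\otimes\K$ is a quotient of $\A^{(2)}$.
The paper \cite{Bo} closes by studying local symmetries of the Bratteli
diagram of $\A$. We are concerned with the global symmetries of these
algebras, which up to approximately inner automorphisms are the order
automorphisms of $\DD_n$. Those preserving a unit were studied, for
functions on a cube, in \cite{DGP,Pa}. We consider the group
\[
\Gamma_n=\big\langle SL_n(\Z),\mu\big\rangle\subseteq\Aut(\DD_n),
\]
where $\mu$ acts on the first two coordinates. It is the analogue for
$\DD_n$ of the group generated by the elementary matrices, and of the
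group of tame automorphisms of a polynomial ring.

The group $\Gamma_2=T$ is simple and acts properly on a Hilbert space
by affine isometries \cite{Fa}. Our main result is that in many
variables simplicity persists, while the second property is replaced
by its opposite. \emph{For every $n\geq100$ the group $\Gamma_n$ is an
infinite simple group with Kazhdan's property {\rm (T)}} (Proposition
\ref{Psimple} and Theorem \ref{Tmain}). It acts faithfully and
minimally on the sphere $S^{n-1}$ by bi-Lipschitz homeomorphisms, and
every non-empty open set supports a non-trivial element.

Infinite simple Kazhdan groups have been obtained as quotients of
hyperbolic groups \cite{Gr} and as Kac--Moody lattices \cite{CR}. As
far as we know, none was known to act non-trivially on a compact
manifold. The results closest in spirit to ours are property (T) for
elementary groups over finitely generated rings \cite{EJ}, for
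$\Aut(\mathbb F_n)$ with $n\geq5$ \cite{KNO,KKN}, and for certain tame
automorphism groups of polynomial rings \cite{CK}. The proofs in
\cite{EJ,CK} rest on nilpotent subgroups, and those in \cite{KNO,KKN}
on computer calculations. Here the rigidity comes from the order of the
dimension group, and no computer is needed.

If property (T) failed, we would find almost orthogonal vectors indexed
by linear forms (Section \ref{S3}). The spectral theorem turns them
into almost disjoint events for a random character of a subgroup of
$\DD_{31}$ (Section \ref{S4}). The hat functions of the Farey
tessellation then show that a union of these events, of measure close
to $3N$, has measure at most $2.51N$, where $N=2^{28}$ (Section
\ref{S5}). The use of spectral measures of abelian subgroups goes back
to Kazhdan, and our version is modeled on \cite{Bu,Sh}. Detecting a
spectral gap by comparing an operator with its square is familiar from
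\cite{Oz,KKN}. The commutator argument for simplicity is due to Higman
\cite{Hi} (see also \cite{Ep}).

\section{The dimension group of $\A$ and its analogues in $n$ variables}
By a \emph{form} we mean a linear form on $\R^n$ with integer
coefficients. Let $\DD_n$ be the group of continuous functions
$f:\R^n\to\R$ for which $\R^n$ is a finite union of rational polyhedral
cones, on each of which $f$ agrees with a form. With the pointwise
order, $\DD_n$ is the free abelian lattice-ordered group on $n$
generators \cite{Be}. In particular it is a countable dimension group.
By \cite{EHS,El} there is a unique stable AF algebra $\A^{(n)}$ with
$K_0(\A^{(n)})\cong\DD_n$, and
\begin{equation}\label{1.1}
\Aut(\A^{(n)})/\overline{\operatorname{Inn}}(\A^{(n)})\cong\Aut(\DD_n).
\end{equation}
Here $\Aut(\DD_n)$ is the group of order automorphisms.

\begin{remark}\label{R1}
We recall from \cite{Mu1,Mu2} how $\A$ fits in. Let $p(i,k)/q(i,k)$,
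$0\leq k\leq 2^i$, be the labels on floor $i$ of the diagram in
\cite{Bo}. The vectors $(p(i,k),q(i,k))$ cut the sector
$0\leq x_1\leq x_2$ into cones spanned by bases of $\Z^2$. The
\emph{hat} $h_{(i,k)}$ is the function that is linear on these cones,
equals $1$ at the $k$th vector, and vanishes at the others. Evaluating
at the mediants gives
\[
h_{(i,k)}=\sum_{|2k-l|\leq1}h_{(i+1,l)},
\]
which is the incidence rule of the diagram. Every rational number in
$[0,1]$ occurs as a label, so $K_0(\A)$ is the group of restrictions of
$\DD_2$ to the sector. The hats are the classes of the minimal
projections of the finite dimensional building blocks. Hence
$\A\otimes\K$ is a quotient of $\A^{(2)}$.
\end{remark}

\section{Generators and simplicity of the group $\Gamma_n$}
Put $L=SL_n(\Z)$. A form is \emph{primitive} if its coefficients are
coprime. A pair of forms is \emph{unimodular} if it is part of a basis
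of the group of forms. For a primitive form $\ell$ and $w\in\Z^n$ with
$\ell(w)=0$, consider the \emph{mutation}
\[
\mu_{\ell,w}(\xi)=\xi+\ell(\xi)^+w,\qquad \xi\in\R^n.
\]
It preserves the function $\ell$, and
\begin{equation}\label{2.1}
\mu_{\ell,w}\mu_{\ell,w'}=\mu_{\ell,w+w'},\qquad
\gamma\mu_{\ell,w}\gamma^{-1}=\mu_{\ell\circ\gamma^{-1},\gamma w}
\quad(\gamma\in L).
\end{equation}
Thus the mutations with a given $\ell$ form a group
$N_\ell\cong\Z^{n-1}$ of homeomorphisms of $\R^n$. From now on
$\Gamma_n$ is defined as the group generated by all mutations. By the
next lemma this agrees with the definition in the introduction.

The group $\Gamma_n$ acts faithfully on $\DD_n$ by
$f\mapsto f\circ g^{-1}$, and it acts on the sphere $S^{n-1}$ of rays.
An element that fixes every ray is the identity, because its linear
pieces lie in $L$. The \emph{support} of an element is the set of
points it moves. Letting $\Gamma_m$ act on $m$ of the coordinates
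embeds it in $\Gamma_n$.

\begin{lemma}\label{L2}
Let $n\geq3$.

{\rm (i)} $L\subseteq\Gamma_n$.

{\rm (ii)} Every mutation is a product of two $L$-conjugates of $\mu$.
Hence $\Gamma_n$ is generated by $L$ and $\mu$.

{\rm (iii)} For every primitive form $\ell$ and every non-empty open
cone $O$, some element of $\Gamma_n$ maps $\{\ell>0\}$ into $O$.
\end{lemma}

\begin{proof}
(i) The product $\mu_{\ell,w}\mu_{-\ell,-w}$ is the transvection
$\xi\mapsto\xi+\ell(\xi)w$, and transvections generate $L$.

(ii) Since $n\geq3$, the group $L$ is transitive on the pairs
$(\ell,w)$ with $\ell$, $w$ primitive and $\ell(w)=0$. Every vector of
$\Z^n\cap\ker\ell$ is a sum of two primitive vectors of this lattice.
Now apply \eqref{2.1}.

(iii) By (i) we may assume that $\ell=x_1$ and that $O$ contains the
first basis vector. For a positive integer $M$ the map
$x_1\mapsto x_1+M\sum_{j>1}|x_j|$ is a product of mutations. It carries
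$\{x_1>0\}$ onto $\{x_1>M\sum_{j>1}|x_j|\}$, which lies in $O$ when $M$
is large.
\end{proof}

Let $t$ be one of the coordinates, and let $f$ be a function of the
others. Write $s_f$ for the \emph{shear} $t\mapsto t+f$. If
$\tau\in\Gamma_{n-1}$ acts on the other coordinates, then
\begin{equation}\label{2.2}
s_fs_{f'}=s_{f+f'},\qquad \tau^{-1}s_f\tau=s_{f\circ\tau}.
\end{equation}

\begin{proposition}\label{Psimple}
For $n\geq3$ the group $\Gamma_n$ is simple.
\end{proposition}

\begin{proof}
Single out three coordinates $x,y,t$. Let $b$ be the mutation
$x\mapsto x+y^+$ and put $f=(x+y^+)^+-x^+$. By \eqref{2.2} the shear
$a=s_f$ lies in $\Gamma_n$. Both $a$ and $b$ are supported in
$\{y>0\}$. Their commutator $b^{-1}aba^{-1}$ is the shear by
\[
f\circ b-f=(x+2y^+)^+-2(x+y^+)^++x^+=\big(y-|x+y|\big)^+ .
\]
This function is $y^+\circ\tau$, where
$\tau(x,y)=(x+|x+y|,\,y-|x+y|)$ is a product of two mutations. Hence
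the commutator is conjugate in $\Gamma_n$ to $s_{y^+}$, and so to
$\mu$.

Let $G$ be a normal subgroup of $\Gamma_n$ and $1\neq g\in G$. Choose a
non-empty open cone $O$ with $gO\cap O=\emptyset$. By Lemma
\ref{L2}(iii) we may conjugate $a$ and $b$ simultaneously to elements
$a'$ and $b'$ supported in $O$. Then $ga'g^{-1}$ is supported in $gO$
and commutes with $b'$. In $\Gamma_n/G$ it has the same image as $a'$,
so the images of $a'$ and $b'$ commute. Thus $\mu\in G$, and
$G=\Gamma_n$ by Lemma \ref{L2}(ii).
\end{proof}

\section{A family of almost orthogonal vectors}\label{S3}
Let $n\geq4$ and let $\pi$ be a unitary representation of $\Gamma_n$ on
a Hilbert space $\HH$. Denote by $P$ the projection onto the $L$-fixed
vectors, and by $Q_\ell$ the projection onto the $N_\ell$-fixed
vectors. Fix $v\in P\HH$ and put
\[
u_\ell=v-Q_\ell v,\qquad \ell\ \mbox{primitive}.
\]
By \eqref{2.1} we have $\pi(\gamma)u_\ell=u_{\ell\circ\gamma^{-1}}$ for
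$\gamma\in L$. Hence neither $\|u_\ell\|$ nor $Pu_\ell$ depends on
$\ell$. Until the end of the proof of Proposition \ref{Pgap} we assume
that
\[
\|u_\ell\|=1,\qquad\mbox{and we put}\qquad
\varepsilon=\|Pu_\ell\|^2 .
\]
The norm of $v$ itself may be very large, and it will play no role. The
function $|g|=\|\pi(g)v-v\|$ satisfies $|gg'|\leq|g|+|g'|$ and
$|g^{-1}|=|g|$. Moreover
\begin{equation}\label{3.1}
|\gamma|=0\quad(\gamma\in L),\qquad
|\mu_{\ell,w}|=\|\pi(\mu_{\ell,w})u_\ell-u_\ell\|\leq2 .
\end{equation}

\begin{lemma}\label{L4}
If the pair $(\ell,\ell')$ is unimodular, then
$|\langle u_\ell,u_{\ell'}\rangle-\varepsilon|\leq2^{3-n}$.
\end{lemma}

\begin{proof}
The group $L$ is transitive on unimodular pairs, so the inner product
has a common value $\alpha$ on them. Let $\mathcal B_R$ be the set of
primitive forms with coefficients in $[-R,R]$. Let $\bar u$ be a weak
cluster point, as $R\to\infty$, of the averages of $u_{\ell'}$ over
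$\ell'\in\mathcal B_R$.

Fix a primitive $\ell$. The pair $(\ell,\ell')$ is unimodular precisely
when the class of $\ell'$ modulo $\Z\ell$ is a primitive vector of the
quotient lattice, which has rank $n-1$. By M\"obius inversion these
$\ell'$ have density $1/\zeta(n-1)$ among all forms, while the
primitive forms have density $1/\zeta(n)$. Their proportion in
$\mathcal B_R$ therefore tends to
\[
\zeta(n)/\zeta(n-1)\geq1-2^{2-n}.
\]
For the remaining $\ell'$ we have
$|\langle u_\ell,u_{\ell'}\rangle-\alpha|\leq2$. It follows that
\[
|\langle u_\ell,\bar u\rangle-\alpha|\leq2^{3-n}\qquad
\mbox{for every primitive }\ell .
\]
This inequality passes to the closed convex hull of the $L$-orbit
$\{u_\ell\}$, which contains $Pu_\ell$. Finally $P\bar u=Pu_\ell$, so
$\langle Pu_\ell,\bar u\rangle=\varepsilon$.
\end{proof}

The groups $N_\ell$ do not commute with each other. The next lemma
allows us to replace them by subgroups that do.

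\begin{lemma}\label{L5}
Let $W$ be a direct summand of rank $k$ of $\Z^n\cap\ker\ell$. Let
$Q_{\ell,W}$ be the projection onto the vectors fixed by all
$\mu_{\ell,w}$ with $w\in W$. Then
\[
\|Q_{\ell,W}v-Q_\ell v\|^2\leq2^{1-k}.
\]
\end{lemma}

\begin{proof}
Choose a basis of $\Z^n\cap\ker\ell$ whose first $k$ vectors span $W$.
It identifies the dual of $N_\ell$ with $\T^{n-1}$, where $\T=\R/\Z$.
The spectral measure $\rho$ of $u_\ell$ for $N_\ell$ is a probability
measure on $\T^{n-1}\setminus\{0\}$. It is $SL_{n-1}(\Z)$-invariant,
because $u_\ell$ is fixed by the stabilizer of $\ell$ in $L$. The left
side of the inequality equals $\sum_{j=k}^{n-2}\rho(C_j)$, where
\[
C_j=\{\theta\in\T^{n-1}:\theta_1=\dots=\theta_j=0,\
\theta_{j+1}\neq0\}.
\]
For each $I\subseteq\{1,\dots,j\}$ consider the element of
$SL_{n-1}(\Z)$ that adds $\theta_{j+1}$ to the coordinates in $I$. The
$2^j$ images of $C_j$ under these elements are pairwise disjoint. Hence
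$\rho(C_j)\leq2^{-j}$.
\end{proof}

\section{Random characters of the dimension group}\label{S4}
Write $n=m+k$ with $m,k\geq1$, and write the points of $\R^n$ as
$(\xi,t)\in\R^m\times\R^k$. The group $\Gamma_m$ acts on $\xi$, and
forms in $\xi$ are regarded as forms on $\R^n$. For $f\in\DD_m$ and
$w\in\Z^k$ put
\[
s_{f,w}(\xi,t)=(\xi,\,t+f(\xi)w).
\]
Let $\DD'$ be the set of $f\in\DD_m$ such that $s_{f,w}\in\Gamma_n$ for
all $w$. By \eqref{2.2} this is a subgroup of $\DD_m$, invariant under
composition with $\Gamma_m$. It contains $\ell^+$ for every primitive
form $\ell$ in $\xi$.

The shears $s_{f,w}$ with $f\in\DD'$ generate a countable abelian
subgroup of $\Gamma_n$, isomorphic to $(\DD')^k$. Its dual is
$X=\operatorname{Hom}(\DD',\T^k)$. Let $\sE$ be the projection-valued
measure on $X$ determined by
\[
\pi(s_{f,w})=\int_X{\mathrm e}^{2\pi{\mathrm i}\,w\cdot\chi(f)}\,
d\sE(\chi),
\]
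and consider the finite measure $\nu(Y)=\|\sE(Y)v\|^2$. For $f\in\DD'$
put
\[
\EE(f)=\{\chi\in X:\chi(f)\neq0\}.
\]
Then $1-\sE(\EE(f))$ is the projection onto the vectors fixed by all
$s_{f,w}$, $w\in\Z^k$. For $\tau\in\Gamma_m$ and a Borel set
$Y\subseteq X$, let $Y^\tau$ be the set of $\chi$ for which the
character $f\mapsto\chi(f\circ\tau)$ belongs to $Y$. The operation
$Y\mapsto Y^\tau$ commutes with unions and complements, and
$\EE(f)^\tau=\EE(f\circ\tau)$.

\begin{lemma}\label{L6}
{\rm (i)} For every Borel set $Y\subseteq X$ and every
$\tau\in\Gamma_m$,
\[
\big|\nu(Y^\tau)^{1/2}-\nu(Y)^{1/2}\big|\leq|\tau| .
\]

{\rm (ii)} For every primitive form $\ell$ in $\xi$,
\[
1-2^{1-k}\leq\nu\big(\EE(\ell^+)\big)\leq1 .
\]

{\rm (iii)} For every unimodular pair $(\ell,\ell')$ of forms in $\xi$,
\[
\nu\big(\EE(\ell^+)\cap\EE(\ell'^+)\big)\leq
\varepsilon+2^{3-n}+2^{(3-k)/2}.
\]
\end{lemma}

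\begin{proof}
(i) From $\tau^{-1}s_{f,w}\tau=s_{f\circ\tau,w}$ we get
$\sE(Y^\tau)=\pi(\tau)^{-1}\sE(Y)\pi(\tau)$. Thus
$\nu(Y^\tau)^{1/2}=\|\sE(Y)\pi(\tau)v\|$, which differs from
$\|\sE(Y)v\|$ by at most $|\tau|$.

(ii) Take $W=0\oplus\Z^k$. Then
$u_\ell':=\sE(\EE(\ell^+))v=v-Q_{\ell,W}v$. Since
$Q_\ell\leq Q_{\ell,W}$, the vectors $u'_\ell$ and $u_\ell-u'_\ell$ are
orthogonal. By Lemma \ref{L5} we have
$\|u_\ell-u'_\ell\|^2\leq2^{1-k}$.

(iii) The measure in question is $\langle u'_\ell,u'_{\ell'}\rangle$.
This differs from $\langle u_\ell,u_{\ell'}\rangle$ by at most
$2\cdot2^{(1-k)/2}$. Now apply Lemma \ref{L4}.
\end{proof}

\section{Hats and Kazhdan's property}\label{S5}
Let $n\geq100$. We take $m=31$, so that $k\geq69$, and name the
coordinates
\[
\xi=(x,\,y_1,y_2,\,z_1,\dots,z_{28}).
\]
Consider the set of forms
\[
\Lambda=\big\{x+\delta_1z_1+\dots+\delta_{28}z_{28}:
\delta_i\in\{0,1\}\big\},\qquad N=\#\Lambda=2^{28}.
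\]
The group $\Gamma_2$ will act on $y=(y_1,y_2)$. For $h\in\DD_2$ let
$\sigma_h$ be the shear $x\mapsto x+h(y)$, and put
$\NN=\{h\in\DD_2:\sigma_h\in\Gamma_m\}$. By \eqref{2.2} this is a
$\Gamma_2$-invariant subgroup of $\DD_2$. It contains the positive
parts of all primitive forms in $y$.

For $h\in\NN$ and $p\in\Lambda$ the function
$(p+h)^+=p^+\circ\sigma_h$ lies in $\DD'$. We can therefore define
\[
Z(h)=\bigcup_{p\in\Lambda}\EE\big((p+h)^+\big).
\]
By Lemma \ref{L6}(ii) and the definitions,
\begin{equation}\label{5.1}
\nu(Z(0))\leq N,\qquad Z(0)^{\sigma_h}=Z(h),\qquad
Z(h)^\tau=Z(h\circ\tau)\quad(\tau\in\Gamma_2).
\end{equation}
The point of using all $p\in\Lambda$ at once is that the single shear
$\sigma_h$ moves all $N$ events. The error in Lemma \ref{L6}(i) then
becomes small compared with $\sqrt N$.

\begin{lemma}\label{L7}
If $h_1,\dots,h_M\in\NN$ satisfy $h_ih_j=0$ for $i\neq j$, then
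\[
\nu\Big(Z(0)\cup\bigcup_{i=1}^MZ(h_i)\Big)\leq
2\Big(\sqrt N+\sum_{i=1}^M|\sigma_{h_i}|\Big)^2 .
\]
\end{lemma}

\begin{proof}
For $I\subseteq\{1,\dots,M\}$ put $h_I=\sum_{i\in I}h_i$. At each point
at most one $h_i$ is non-zero, so for every $p\in\Lambda$
\begin{equation}\label{5.2}
(p+h_I)^+=p^++\sum_{i\in I}\big((p+h_i)^+-p^+\big).
\end{equation}
Let $\chi$ belong to the union in the statement. There is
$p\in\Lambda$ for which the elements $c_0=\chi(p^+)$ and
$c_i=\chi((p+h_i)^+)$, $1\leq i\leq M$, of $\T^k$ are not all zero. By
\eqref{5.2},
\[
\chi\big((p+h_I)^+\big)=c_0+\sum_{i\in I}(c_i-c_0).
\]
If all $c_i$ equal $c_0$, this is non-zero for every $I$. If
$c_i\neq c_0$ for some $i$, it is non-zero for at least one member of
each pair $I$, $I\cup\{i\}$ with $i\notin I$. In both cases $\chi$ lies
in $Z(h_I)$ for at least half of the sets $I$.

The measure of the union is thus at most $2\max_I\nu(Z(h_I))$. By
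\eqref{5.1} and Lemma \ref{L6}(i),
\[
\nu(Z(h_I))^{1/2}\leq\sqrt N+|\sigma_{h_I}|
\leq\sqrt N+\sum_{i=1}^M|\sigma_{h_i}| .\qedhere
\]
\end{proof}

We apply the lemma to the hats over the Farey arcs $[j,j+1]$. For
$j\in\Z$ put
\[
a_j=(j+1)y_2-y_1,\qquad b_j=y_1-jy_2,\qquad H_j=\min(a_j,b_j)^+ .
\]
The function $H_j$ is non-zero exactly on the cone
$\{jy_2<y_1<(j+1)y_2\}$. These cones are pairwise disjoint and lie in
$\{y_2>0\}$. With $B^{-1}(y_1,y_2)=(y_1-y_2,y_2)$ we have
\begin{equation}\label{5.3}
H_j\circ B^{-1}=H_{j+1}.
\end{equation}
Let $\tau_j\in\Gamma_2$ be the mutation $\mu_{\ell,w}$ with
\[
\ell=a_j-b_j=(2j+1)y_2-2y_1,\qquad w=-(2j+1,2).
\]
Here $a_j(w)=b_j(w)=-1$, so
$a_j\circ\tau_j=a_j-(a_j-b_j)^+=\min(a_j,b_j)$. The map $\tau_j$ is the
identity on $\{\ell\leq0\}$ and preserves $\{\ell>0\}$. On the latter
set $H_i$ vanishes whenever $i>j$. Consequently
\begin{equation}\label{5.4}
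a_j^+\circ\tau_j=H_j,\qquad H_i\circ\tau_j=H_i\quad(i>j).
\end{equation}
In particular $\sigma_{H_j}=\tau_j^{-1}\sigma_{a_j^+}\tau_j$ is a
product of three mutations. So $H_j\in\NN$, and $|\sigma_{H_j}|\leq6$
by \eqref{3.1}.

We also need the opposite family. Put
\[
\widetilde H_j(y)=-H_j(-y),\qquad
\widetilde a_j(y)=-a_j(-y)^+=\min(a_j(y),0),\qquad
\widetilde\tau_j(y)=-\tau_j(-y).
\]
The maps $\widetilde\tau_j$ and $\sigma_{\widetilde a_j}$ are
mutations. Equalities \eqref{5.3} and \eqref{5.4} remain true when
$H_j$, $a_j^+$, $\tau_j$ are replaced by $\widetilde H_j$,
$\widetilde a_j$, $\widetilde\tau_j$. Hence $\widetilde H_j\in\NN$ and
$|\sigma_{\widetilde H_j}|\leq6$. The functions $\widetilde H_j$ vanish
outside $\{y_2<0\}$, so the product of any two distinct functions from
the two families is zero.

\begin{proposition}\label{Pgap}
Let $n\geq100$. If $v\in P\HH$ and $\|u_\ell\|=1$, then
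$\|Pu_\ell\|^2>2^{-34}$.
\end{proposition}

\begin{proof}
We estimate the measure of $Y=Z(0)\cup Z(a_0)\cup Z(a_1)$ in two ways.

\emph{Upper bound.} Consider the set
\[
U=Z(0)\cup\bigcup_{i=1}^{21}\big(Z(H_i)\cup Z(\widetilde H_i)\big).
\]
Since $\sqrt N=2^{14}$, Lemma \ref{L7} gives
\[
\nu(U)\leq2\big(\sqrt N+42\cdot6\big)^2\leq2.07N .
\]
For $j\in\Z$ put
\[
V_j=Z(0)\cup\bigcup_{j<i\leq j+20}Z(H_i).
\]
The sets $Z(H_j)\setminus V_j$, $j\in\Z$, all have the same measure.
This follows from \eqref{5.1}, \eqref{5.3} and Lemma \ref{L6}(i),
because $|B^{-1}|=0$. For $1\leq j\leq20$ they are pairwise disjoint
subsets of $U$. Their common measure is thus at most $\nu(U)/20$.

By \eqref{5.1} and \eqref{5.4},
\[
\big(Z(a_j^+)\setminus V_j\big)^{\tau_j}=Z(H_j)\setminus V_j .
\]
Also $V_0$ and $V_1$ are contained in $U$. For $j=0,1$, Lemma
\ref{L6}(i) therefore gives
\[
\nu\big(Z(a_j^+)\setminus U\big)\leq
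\Big(\sqrt{2.07N/20}+2\Big)^2\leq0.11N .
\]
The same argument with the opposite family gives
$\nu(Z(\widetilde a_j)\setminus U)\leq0.11N$ for $j=0,1$.

For every $p\in\Lambda$ we have the pointwise identity
\[
(p+a_j)^+=(p+a_j^+)^++(p+\widetilde a_j)^+-p^+ .
\]
A character that vanishes on the three terms on the right also vanishes
on the left side. Hence
$Z(a_j)\subseteq Z(0)\cup Z(a_j^+)\cup Z(\widetilde a_j)$, and
\begin{equation}\label{5.5}
\nu(Y)\leq2.07N+4\cdot0.11N=2.51N .
\end{equation}

\emph{Lower bound.} The set $Y$ is the union of the sets $\EE(\ell^+)$,
where $\ell$ runs over the $3N$ forms $p+c$ with $p\in\Lambda$ and
$c\in\{0,a_0,a_1\}$. Any two of these forms make a unimodular pair.
Indeed, both have $x$-coefficient $1$. Their difference does not
involve $x$, and it has a coefficient equal to $\pm1$, because
\[
a_0=y_2-y_1,\qquad a_1=2y_2-y_1,\qquad a_1-a_0=y_2 .
\]
Suppose that $\varepsilon\leq2^{-34}$. By Lemma \ref{L6}, each of the
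$3N$ sets has measure at least $1-2^{-68}$, and the intersection of any
two has measure at most
\[
2^{-34}+2^{-97}+2^{-33}\leq2^{-32}.
\]
Bonferroni's inequality now yields
\[
\nu(Y)\geq3N\Big(1-2^{-68}-\frac{3N}{2}\cdot2^{-32}\Big)
=3N\Big(\frac{29}{32}-2^{-68}\Big)>2.7N .
\]
This contradicts \eqref{5.5}.
\end{proof}

\begin{theorem}\label{Tmain}
For every $n\geq100$ the group $\Gamma_n$ has Kazhdan's property
{\rm (T)}. Moreover, if $\pi$ is a unitary representation of $\Gamma_n$
without non-zero invariant vectors, then
\begin{equation}\label{5.6}
\|\pi(\mu)v-v\|\geq2^{-18}\|v\|
\end{equation}
for every $SL_n(\Z)$-fixed vector $v$.
\end{theorem}

\begin{proof}
Fix a primitive $\ell$ and consider the positive operator
$S=P(1-Q_\ell)P$ on $P\HH$. For $v\in P\HH$ we have
\[
Sv=Pu_\ell,\qquad \langle Sv,v\rangle=\|u_\ell\|^2 .
\]
If $Sv=0$, then $v$ is fixed by $L$ and $N_\ell$, hence by $\Gamma_n$.
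So $S$ is injective.

Suppose that the spectrum of $S$ meets the interval $(0,2^{-34})$.
Choose $v$ in the corresponding spectral subspace with
$\langle Sv,v\rangle=1$. Then $\|u_\ell\|=1$ and
$\|Pu_\ell\|^2=\langle S^2v,v\rangle\leq2^{-34}$, contrary to
Proposition \ref{Pgap}. Together with injectivity this gives
$S\geq2^{-34}$.

Now let $v\in P\HH$ be arbitrary. The vector $Q_\ell v$ lies in the
closed convex hull of $\pi(N_\ell)v$. By Lemma \ref{L2}(ii),
\[
2^{-17}\|v\|\leq\|v-Q_\ell v\|\leq\sup_{g\in N_\ell}\|\pi(g)v-v\|
\leq2\|\pi(\mu)v-v\| ,
\]
which is \eqref{5.6}.

Finally, suppose that there are unit vectors $v_i$ with
$\|\pi(g)v_i-v_i\|\to0$ for every $g\in\Gamma_n$. The group $SL_n(\Z)$
has property (T) for $n\geq3$ (see \cite{BHV}), so
$\|v_i-Pv_i\|\to0$. The vectors $Pv_i$ then violate \eqref{5.6} for
large $i$. Thus a representation without non-zero invariant vectors has
no almost invariant vectors.
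\end{proof}

\section{Actions on spheres and operator algebras}
We use two known results. The first is due to Bridson and Vogtmann
\cite{BV}: if $n\geq3$ and $d<n-1$, then every action of $SL_n(\Z)$ on
$S^d$ by homeomorphisms is trivial. The second is due to Le Boudec and
Matte Bon \cite{LM}. Let $G$ be a countable group of homeomorphisms of
a Hausdorff space, and suppose that for every non-empty open set the
elements supported in it form a non-amenable group. Then $C^*_r(G)$ is
simple.

\begin{cor}
For $n\geq100$ the groups $\Gamma_n$ are pairwise non-isomorphic
infinite simple Kazhdan groups. The group $\Gamma_n$ acts faithfully
and minimally on $S^{n-1}$ by bi-Lipschitz homeomorphisms, and it has
no non-trivial action on a sphere of smaller dimension.
\end{cor}

\begin{proof}
A mutation is a positively homogeneous bi-Lipschitz homeomorphism of
$\R^n$, so it induces a bi-Lipschitz homeomorphism of the sphere.
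Minimality follows from Lemma \ref{L2}(iii). The kernel of an action on
a smaller sphere contains $L$ by \cite{BV}, and so equals $\Gamma_n$ by
Proposition \ref{Psimple}. In particular the isomorphism class of
$\Gamma_n$ determines $n$.
\end{proof}

\begin{cor}
For $n\geq3$ the $C^*$-algebra $C^*_r(\Gamma_n)$ is simple. For
$n\geq100$ the von Neumann algebra of $\Gamma_n$ is a ${\rm II}_1$
factor with property {\rm (T)}, and the group
$\Aut(\A^{(n)})/\overline{\operatorname{Inn}}(\A^{(n)})$ contains an
infinite simple Kazhdan group.
\end{cor}

\begin{proof}
Single out three coordinates $x,y,t$, and put
\[
c(x,y)=(x+y^+)^+-(x-y^+)^+-y^+ .
\]
This function vanishes for $y\leq0$ and equals $x$ for $|x|<y$. By
\eqref{2.2} the shears $t\mapsto t+2c(x,y)$ and $x\mapsto x+2c(t,y)$
lie in $\Gamma_n$, and they are supported in $\{y>0\}$. They fix the
basis vector in the direction of $y$. Near this vector they act on
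$(x,t)$ by the matrices
$\left[\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right]$ and
$\left[\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right]$, so they
generate a free group of rank two. By Lemma \ref{L2}(iii) every
non-empty open subset of $S^{n-1}$ supports a conjugate of this free
group, and \cite{LM} applies.

In an infinite simple group every non-trivial conjugacy class is
infinite. The von Neumann algebra of $\Gamma_n$ is therefore a
${\rm II}_1$ factor, and it inherits property (T) from the group
\cite{CJ}. The last assertion follows from \eqref{1.1}.
\end{proof}

\begin{remark}
The bound $100$ has not been optimized, but the method does require
many variables. Property (T) fails for $n=2$, and we do not know the
least $n$ for which it holds. For $n\geq3$ we also leave open whether
$\Gamma_n$ is finitely presented, and whether it contains all
orientation preserving elements of $\Aut(\DD_n)$.
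\end{remark}

\end{document}
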